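\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dia}[1]{\langle #1\rangle}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\dv}{div}
\newcommand{\tors}{\mathrm{tors}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
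\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Division fields of elliptic curves of small height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve of bounded height over a number field $K$, and suppose that all of $E[N]$ is $K$-rational.
The torsion bounds of Masser and David give $[K:\Q]\gg N^2/\log N$, and the exponent $2$ is attained by curves with complex multiplication.
We prove that curves without complex multiplication satisfy
\[
[K:\Q]\gg N^{4-\sqrt2-\varepsilon},\qquad 4-\sqrt2=2.585\ldots,
\]
uniformly in $K$ and in the degree of $j(E)$.
More precisely, we bound the degree of a division field in terms of its root discriminant, and we reach the optimal exponent $4$ when the root discriminant is at least $N^{2-o(1)}$.
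The proof combines the Eichler--Shimura congruence with the Hodge index theorem on the arithmetic surface $X(N)$, and it uses no transcendence theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$, and let $h(E)$ be the absolute logarithmic Weil height of $j(E)$.
In 1972, Serre showed that the division fields of $E$ are essentially as large as possible, unless $E$ has complex multiplication (CM).

\begin{theorem}[Serre \cite{Serre}]
If $E/K$ does not have CM, then $[K(E[N]):K]\gg_{E,K}\#\GL_2(\Z/N\Z)$.
\end{theorem}

Much less is known when $E$ and $K$ vary.
Merel \cite{Merel} bounded $\#E(K)_{\tors}$ in terms of $d=[K:\Q]$ alone.
Hindry and Silverman \cite{HS} asked for the true order of growth in $d$.
For CM curves it is $d\log\log d$, by Breuer \cite{Breuer} and Clark--Pollack \cite{CP}.
For non-CM curves, Breuer's examples reach only $\sqrt{d\log\log d}$.
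A matching upper bound would say that full $N$-torsion requires degree $N^{4-o(1)}$; see \cite{Bourdon} for the relation between such bounds and Serre's uniformity question.

The question remains open for curves of bounded height, where transcendence theory gives the following.

\begin{theorem}[Masser \cite{Masser}; David \cite{David}]\label{thm:MD}
If $h(E)\le H$ and $d\ge2$, then $\#E(K)_{\tors}\ll_H d\log d$.
In particular, if $E[N]\subset E(K)$ and $N\ge 2$, then $d\gg_H N^2/\log N$.
\end{theorem}

Theorem \ref{thm:MD} includes CM curves, and a fixed CM curve acquires its $N$-torsion in degree $O(N^2)$.
The tool which separates the two kinds of curves is the isogeny theorem.
It leads to effective forms of Serre's theorem, due to Masser--W\"ustholz \cite{MW}, Le Fourn \cite{LeFourn}, and Lombardo \cite{Lombardo}.
These results need the degree of $j(E)$ to be small compared with $N$.
For example, the one in \cite{LeFourn} applies to a prime $N$ only if $[\Q(j(E)):\Q]<N^{1/2}$.

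\subsection{Statement of main results}
Our first theorem improves Theorem \ref{thm:MD} by a power of $N$ for non-CM curves, with no condition on the degree of $j(E)$.

\begin{thmx}\label{thm:A}
For every $\varepsilon>0$ there is a constant $C$ with the following property.
If $E$ is a non-CM elliptic curve over a number field $K$ and $E[N]\subset E(K)$, then
\[
[K:\Q]\ \ge\ e^{-C(1+h(E))}\,N^{4-\sqrt2-\varepsilon}.
\]
\end{thmx}

This follows from a sharper statement, which says that a division field of small degree must have little ramification.
Let $K_N$ be the field of moduli of $E$ together with a basis of $E[N]$.
It does not depend on the basis.
Write $\rd(k)=|\disc k|^{1/[k:\Q]}$ for the root discriminant of a number field $k$.

\begin{thmx}\label{thm:B}
For every $\varepsilon>0$ there is a constant $C$ such that, for every non-CM elliptic curve $E/\Qbar$ and every $N\ge1$,
\[
[K_N:\Q]\ \ge\ e^{-C(1+h(E))}\,N^{4-\varepsilon}\,\min\Bigl(1,\frac{\rd(K_N)}{N^2}\Bigr)^{\sqrt2}.
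\]
\end{thmx}

The exponent $4$ cannot be increased, since $[K_N:\Q]\le N^4$ when $j(E)\in\Q$.
By the Weil pairing, $K_N$ contains $\zeta_N$, so
\begin{equation}\label{eq:rd}
\rd(K_N)\ \ge\ \rd(\Q(\zeta_N))=N\prod_{\ell\mid N}\ell^{-1/(\ell-1)}=N^{1-o(1)}.
\end{equation}
If $E[N]\subset E(K)$, then $K_N\subset K$.
Thus Theorem \ref{thm:B} implies Theorem \ref{thm:A}.

\begin{corollary}
Let $E/K$ be a non-CM elliptic curve, let $\rho_{E,N}$ be its mod $N$ Galois representation, and let $\varepsilon$ and $C$ be as in Theorem \ref{thm:A}.
\begin{enumerate}
\item The image of $\rho_{E,N}$ has index at most $e^{C(1+h(E))}\,[K:\Q]\,N^{\sqrt2+\varepsilon}$ in $\GL_2(\Z/N\Z)$.
\item If $E(K)\supset\Z/M\Z\oplus\Z/N\Z$ with $M\mid N$, then $[K:\Q]\ge e^{-C(1+h(E))}M^2N^{2-\sqrt2-\varepsilon}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:A} over $K(E[N])$.
For (1), use $\#\GL_2(\Z/N\Z)\le N^4$.
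For (2), use $[K(E[N]):K]\le(N/M)^2$.
\end{proof}

\begin{remark}[What remains open]
These results do not settle the question of Hindry and Silverman.
The exponent in Theorem \ref{thm:A} falls short of $4$, and the dependence on the height is exponential.
Part (2) of the corollary saves a power over Theorem \ref{thm:MD} only when $M>N^{\sqrt2-1+\varepsilon}$, so it gives nothing new for cyclic torsion.
\end{remark}

\subsection{Strategy}
A curve with full level structure defines a horizontal divisor $D$ on the arithmetic surface $X(N)$.
We construct an effective combination $Z$ of Hecke translates of $D$ with positive self-intersection.
By the Hodge index theorem, such a divisor must have large degree.
The construction has four ingredients:
\begin{itemize}
\item a lower bound for the self-intersection of $D$, from the adjunction formula (\S\ref{ss:adj});
\item the Eichler--Shimura congruence, which forces $D$ to meet $T_\ell D$ above $\ell$ (\S\ref{ss:frob});
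\item bounds for the primes of supersingular reduction (\S\ref{sec:ss}); and
\item multiplicative weights which add up the contributions of many primes (\S\ref{ss:weights}).
\end{itemize}
The number $\sqrt2$ comes from using $T_\ell$ and its transpose together.

The use of Frobenius congruences to bound heights from below goes back to Dobrowolski \cite{Dobrowolski}, and our weights resemble those of the resonance method \cite{Sound}.
Section \ref{sec:ss} adapts arguments of Bombieri--Zannier \cite{BZ}, Kaneko \cite{Kaneko}, and Elkies \cite{Elkies}.
The proof of Lemma \ref{lem:rare} uses a product set argument in the manner of \cite{BKS}.

\subsection{Outline of paper}
Section \ref{sec:back} collects the facts we need about heights and modular curves.
We estimate intersection numbers in Section \ref{sec:int} and supersingular reduction in Section \ref{sec:ss}.
Section \ref{sec:amp} reduces Theorem \ref{thm:B} to an asymptotic statement and introduces the weights.
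The proof then splits according to the number of diamond operators fixing $D$, and Sections \ref{sec:small} and \ref{sec:large} treat the two cases.

\subsection{Conventions}
The letter $\ell$ always denotes a prime.
For each $\ell$ we fix an embedding $\Qbar\subset\Qbar_\ell$ and write $v_\ell$ for the valuation with $v_\ell(\ell)=1$.
We write $\sigma(m)$ for the sum of the divisors of $m$, $\nu(m)$ for the number of its prime factors, and $t_+=\max(t,0)$.
Non-CM means without complex multiplication over $\Qbar$.
Implied constants are absolute unless a subscript indicates otherwise.

\section{Background}\label{sec:back}

This section contains only known results.

\subsection{Heights}
Let $\Xi$ be a finite Galois-stable multiset of non-zero algebraic numbers.
The product formula gives
\begin{equation}\label{eq:liouville}
\sum_\ell\log\ell\sum_{\xi\in\Xi}v_\ell(\xi)_+\ \le\ \sum_{\xi\in\Xi}h(\xi).
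\end{equation}
If $\alpha$ has degree $r$, then Mahler's inequality gives $\log|\disc\Q(\alpha)|\ll r^2(1+h(\alpha))$.

The modular polynomial $\Phi_n$ has degree and logarithmic height $O_\varepsilon(n^{1+\varepsilon})$ \cite{Cohen}.
The class polynomial $H_\delta$ of the order of discriminant $-\delta$ has degree and logarithmic height $O_\varepsilon(\delta^{1/2+\varepsilon})$ \cite{Enge}.
If $E\to E'$ is an isogeny of degree $n$, then by \cite{Pazuki}
\begin{equation}\label{eq:isog}
h(E')\le h(E)+12\log n+O(1).
\end{equation}
All cyclic isogenies between two given non-CM curves over $\Qbar$ have the same degree, and it divides the degree of every other isogeny between them.

\subsection{The arithmetic surface $X(N)$}\label{ss:model}
Suppose that $12\mid N$.
Let $Y/\Q$ be the curve classifying triples $(E,P,Q)$ with $P,Q$ a basis of $E[N]$.
It is a geometrically connected curve over $\Q(\zeta_N)$, and $Y(\C)$ is a disjoint union of hyperbolic surfaces $\Gamma(N)\backslash\mathbb{H}$.
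Let $\cX$ be the normalization of the $j$-line $\PP^1_\Z$ in $Y$.
The map $j\colon\cX\to\PP^1_\Z$ is finite of degree
\[
\varpi=\tfrac12\#\GL_2(\Z/N\Z)=N^{4-o(1)}.
\]
By Katz--Mazur \cite[Theorems 5.1.1 and 10.9.1]{KM}, the scheme $\cX$ is regular, it is smooth over $\Z[1/N]$, and its completion along the cusps is a disjoint union of copies of $\operatorname{Spf}\Z[\zeta_N][[q^{1/N}]]$.
(The condition $12\mid N$ makes the moduli problem representable over $\Z$.)

\subsection{Hecke correspondences}
For $a\in(\Z/N\Z)^\times$ and for squarefree $m$ prime to $N$, put
\[
\dia a(E,P,Q)=(E,aP,aQ),\qquad T_m(E,P,Q)=\sum_{\#G=m}(E/G,\ P+G,\ Q+G).
\]
These operators commute.
The correspondence $T_m$ has degree $\sigma(m)$, it is multiplicative in $m$, and its transpose is $T_m^t=\dia m^{-1}T_m$.
We have
\begin{equation}\label{eq:TT}
T_\ell^tT_\ell=(\ell+1)+\dia\ell^{-1}T^{\mathrm{cyc}}_{\ell^2},
\end{equation}
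where $T^{\mathrm{cyc}}_{\ell^2}$ is the sum over the cyclic subgroups of order $\ell^2$.

Let $\cX_m$ be the normalization of $\cX$ in the cover of $Y$ which classifies $G$.
The curve $\Phi_m=0$ in $\PP^1_\Z\times\PP^1_\Z$ is finite over both factors, so the two maps defining $T_m$ extend to finite maps $\pi_1,\pi_2\colon\cX_m\to\cX$.
They are flat because $\cX$ is regular and $\cX_m$ is a normal surface.

For $\ell\nmid N$, let $F$ be the Frobenius endomorphism of $\cX_{\F_\ell}$.
The Eichler--Shimura congruence states that
\begin{equation}\label{eq:ES}
T_\ell\equiv F_*+\dia\ell F^*\pmod\ell.
\end{equation}

\subsection{Canonical subgroups}
Let $\ell\ge5$, and let $E$ be an elliptic curve over $\Qbar_\ell$.
If $E$ has good reduction, let $w(E)\in[0,1]$ be the valuation of its Hasse invariant, truncated at $1$.
Otherwise put $w(E)=0$.
Thus $w(E)>0$ exactly when $E$ has supersingular reduction.

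There are at most $\ell$ supersingular residue discs on the $j$-line.
Since the Hasse invariant has simple zeros, each disc contains a point $s$ such that
\begin{equation}\label{eq:hasse}
w(E)\le v_\ell(j(E)-s)
\end{equation}
whenever $j(E)$ lies in that disc.
One may take $s$ to be the $j$-invariant of the zero of the Eisenstein series of weight $\ell-1$ in the disc.

\begin{theorem}[Lubin, Katz {\cite[Theorems 3.1 and 3.10.7]{Katz}}]\label{thm:can}
Suppose that $w=w(E)<\ell/(\ell+1)$.
Then $E$ has a canonical subgroup of order $\ell$, which agrees with the kernel of Frobenius modulo $\ell^{1-w}$.
If $G$ is any other subgroup of order $\ell$, then $w(E/G)=w/\ell$, and the canonical subgroup of $E/G$ is $E[\ell]/G$.
\end{theorem}

For a Tate curve the canonical subgroup is $\mu_\ell$.

\section{Computing intersection numbers on $X(N)$}\label{sec:int}

Throughout this section $12\mid N$.
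A \textsf{divisor} will mean a real linear combination of closed points of $Y$, each identified with its closure in $\cX$.
Degrees are taken over $\Q$.

\subsection{A Hecke-invariant pairing}
Fix a smooth convex function $\psi$ on $\mathbb{R}$ with $\psi(s)=0$ for $s\le1$ and $\psi(s)=s-2$ for $s\ge3$.
For $\tau,\tau'$ on the same component of $Y(\C)$, put
\[
g(\tau,\tau')=\sum_{\gamma\in\Gamma(N)}\psi\Bigl(\log\Bigl|\frac{\tau-\overline{\gamma\tau'}}{\tau-\gamma\tau'}\Bigr|\Bigr),
\]
and put $g=0$ for points on different components.
This function is symmetric and non-negative, and each summand depends only on a hyperbolic distance.

For a closed point $Z$, the function $g_Z=\sum_{z\in Z(\C)}g(\cdot,z)$ vanishes near the cusps.
The rule $\|1_Z\|=e^{-g_Z}$ defines a smooth hermitian line bundle $\overline\cO(Z)$ on $\cX$.
Its curvature is non-negative, because a convex function of a harmonic function is subharmonic.

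\begin{definition}
For closed points $Z,Z'$ of $Y$, let $[Z,Z']=\adeg(\overline\cO(Z)|_{Z'})$.
Extend this bilinearly to divisors.
\end{definition}

\begin{lemma}\label{lem:pairing}
The pairing is symmetric and invariant under the diamond operators.
Moreover:
\begin{enumerate}
\item $[Z,Z']\ge0$ if $Z$ and $Z'$ are effective and have no common component;
\item $[T_mZ,Z']=[Z,T_m^tZ']$.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct closed points,
\[
[Z,Z']=\log\#\Gamma(Z\cap Z',\cO)+\sum_{z\in Z(\C),\ z'\in Z'(\C)}g(z,z').
\]
This gives symmetry and (1).
The diamond operators are automorphisms of $\cX$ and isometries of $Y(\C)$, which gives invariance.

Over $Y(\C)$, the maps $\pi_1$ and $\pi_2$ are locally isometric coverings, so $\pi_{2*}\pi_1^*g_Z=g_{T_mZ}$.
Hence $\overline\cO(T_mZ)$ is the norm along $\pi_2$ of $\pi_1^*\overline\cO(Z)$.
By the projection formula, both sides of (2) equal $\adeg(\pi_1^*\overline\cO(Z)|_{\pi_2^*Z'})$.
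\end{proof}

\subsection{An upper bound via the Hodge index theorem}

\begin{proposition}\label{prop:hodge}
Let $Z$ be an effective divisor supported on elliptic curves of height at most $H$.
Then
\[
[Z,Z]\ll(1+H)\,\frac{(\deg Z)^2}{\varpi}\qquad\text{whenever }[Z,Z]\ge0.
\]
\end{proposition}

\begin{proof}
Write $\overline Z$ for the class of $\overline\cO(Z)$, defined by linearity.
Its arithmetic self-intersection is
\[
\overline Z{}^2=[Z,Z]+\int_{\cX(\C)}g_Z\,c_1(\overline Z)\ \ge\ [Z,Z].
\]
Let $\overline J$ be the pull-back by $j$ of $\cO(1)$ with the Fubini--Study metric.
It has degree $\varpi$, and $\overline J{}^2\ge0$.
Its curvature is at most an absolute constant times the hyperbolic area form, since the ratio descends to $Y(1)$ and tends to $0$ at the cusp.
Therefore
\[
\overline J\cdot\overline Z=\adeg(\overline J|_Z)+\int g_Z\,c_1(\overline J)\le(H+O(1))\deg Z.
\]
By the theorem of Faltings and Hriljac \cite{Faltings,Hriljac} (see \cite{Moriwaki} for arbitrary smooth metrics), a class of degree $0$ on the generic fiber has non-positive self-intersection.
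We apply this to $\overline Z-(\deg Z/\varpi)\overline J$ and obtain
$\overline Z{}^2\le2(\deg Z/\varpi)\,\overline J\cdot\overline Z$.
\end{proof}

\subsection{A lower bound via adjunction}\label{ss:adj}

\begin{proposition}\label{prop:adj}
Let $D$ be a closed point of $Y$ of degree $d$, with residue field $k$ and underlying elliptic curve $E$.
Then
\[
[D,D]\ \ge\ d\,\bigl(\log\rd(k)-2\log N-\tfrac16h(E)-O(1)\bigr).
\]
\end{proposition}

\begin{proof}
Let $\omega$ be the dualizing sheaf of $\cX$ over $\Z$.
Over $Y(\C)$ we give it the metric $\|d\tau\|=\operatorname{Im}\tau$.

Write $D=\Spec R$, where $R$ is an order of $k$.
Adjunction identifies $\omega\otimes\cO(D)|_D$ with $\Hom(R,\Z)$.
The trace form generates a submodule of index $|\disc R|\ge|\disc k|$.
At a point $\tau_0\in D(\C)$ it corresponds to $d\tau\otimes1_D/(\tau-\tau_0)$, whose norm is at most $e^2/2$ by the definition of $g$.
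Hence
\begin{equation}\label{eq:adjunction}
[D,D]+\adeg(\overline\omega|_D)\ \ge\ \log|\disc k|-O(d).
\end{equation}

To bound the second term, we use the rational section
\[
\vartheta=\frac{(dj)^{6}}{j^4(j-1728)^3}=\Delta(q)\Bigl(\frac{dq}{q}\Bigr)^{6}
\]
of $\omega^{\otimes6}$.
It has no zero or pole on $Y$.
Near a cusp, put $t=q^{1/N}$.
There $\vartheta$ is a unit times $N^6t^{N-6}(dt)^6$, and $\omega$ is generated by $\mathfrak d^{-1}dt$, where $\mathfrak d$ is the different of $\Z[\zeta_N]$.
The ideal $\mathfrak d$ divides $N$.
Since $j$ is finite, every irreducible component of a closed fiber of $\cX$ meets a cusp.
This computation therefore determines the whole divisor of $\vartheta$, and
\[
\dv\vartheta\ \le\ j^*(\infty)+12\dv(N).
\]
On $Y(\C)$ we have $\|\vartheta\|=(2\pi)^6|\Delta|(\operatorname{Im}\tau)^6\gg1/\max(1,|j|)$.
Summing over all places gives
\[
6\,\adeg(\overline\omega|_D)\le d\,\bigl(h(E)+12\log N+O(1)\bigr).
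\]
Now apply \eqref{eq:adjunction}.
\end{proof}

\subsection{Lower bounds via Frobenius}\label{ss:frob}
The congruence \eqref{eq:ES} has two branches.
The first always contributes to $[Z,T_\ell Z]$.
The second also contributes when $\dia\ell$ fixes $Z$, provided that $Z$ stays away from the supersingular points, where the branches cross.

\begin{proposition}\label{prop:frob}
Let $\ell\nmid N$.
Let $Z$ be a sum of distinct closed points which has no component in common with $T_\ell Z$.
\begin{enumerate}
\item We have $[Z,T_\ell Z]=[Z,T_\ell^tZ]\ge\deg Z\cdot\log\ell$.
\item If $\dia\ell Z=Z$, then $[Z,T_\ell Z]\ge\sum_{z\in Z(\Qbar_\ell)}(2-4w(z))\log\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
The equality in (1) follows from Lemma \ref{lem:pairing}.
All local contributions to $[Z,T_\ell Z]$ are non-negative, so it suffices to bound the one above $\ell$.

The special fiber $Z_{\F_\ell}$ is an $\F_\ell$-rational divisor on a smooth curve, so $F_*Z_{\F_\ell}=Z_{\F_\ell}$.
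By \eqref{eq:ES}, we get $(T_\ell Z)_{\F_\ell}\ge Z_{\F_\ell}$.
Thus the scheme $Z\cap T_\ell Z$ contains $Z_{\F_\ell}$, whose coordinate ring has $\ell^{\deg Z}$ elements.
This proves (1).

For $y\in\cX(\overline\Z_\ell)$, put $i(y)=v_\ell(f(y))$, where $f$ is a local equation of $Z$ at the reduction of $y$.
The contribution above $\ell$ is
\[
\log\ell\sum_{z\in Z(\Qbar_\ell)}\ \sum_{y\in T_\ell z}i(y).
\]
We show that the inner sum is at least $2-4w$, where $w=w(z)$.
This is clear if $w\ge1/2$, so assume that $w<1/2$.
Note that if $y\equiv F(y')$ modulo $\ell^s$ with $0<s\le1$, then $f(y)\equiv f(y')^\ell$ modulo $\ell^s$.

Let $y_0$ be the quotient of $z$ by its canonical subgroup.
By Theorem \ref{thm:can}, $y_0\equiv F(z)$ modulo $\ell^{1-w}$.
Since $f(z)=0$, we get $i(y_0)\ge1-w$.

Let $y$ be one of the other $\ell$ points of $T_\ell z$.
Its quotient by its canonical subgroup is $\dia\ell z$, which lies on $Z$.
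Thus $\dia\ell z\equiv F(y)$ modulo $\ell^{1-w/\ell}$, and so $\ell\, i(y)\ge1-w/\ell$.
The inner sum is therefore at least $(1-w)+(1-w/\ell)\ge2-4w$.
\end{proof}

\section{Bounding supersingular reduction}\label{sec:ss}

To apply Proposition \ref{prop:frob}(2), we must show that $w$ is usually small.
Let $E/\Qbar$ be a non-CM curve, and put $h=h(E)$ and $r=[\Q(j(E)):\Q]$.
For $\ell\ge5$, let $w_\ell$ be the average of $w$ over the $r$ conjugates of $j(E)$ in $\Qbar_\ell$.
We will control $w_\ell$ when $\ell\le r$ and when $\ell$ is somewhat larger than $r^3$.
We do not need any information about the primes in between.

\subsection{Small primes}

\begin{lemma}\label{lem:smallprimes}
We have $\sum_{5\le\ell\le r}w_\ell^2\,\dfrac{\log\ell}{\ell}\le2h+O(1)$.
\end{lemma}

\begin{proof}
Fix $\ell$.
For $0<u<1$, let $n(u)$ be the number of conjugates of $j(E)$ with $w>u$.
By \eqref{eq:hasse}, two such conjugates $\alpha,\beta$ in the same residue disc satisfy $v_\ell(\alpha-\beta)>u$.
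There are at most $\ell$ discs, so there are at least $n(u)^2/\ell-r$ such ordered pairs with $\alpha\ne\beta$.
Since $\int_0^1n(u)\,du=rw_\ell$, integration and the Cauchy--Schwarz inequality give
\[
\sum_{\alpha\ne\beta}v_\ell(\alpha-\beta)_+\ \ge\ \frac{r^2w_\ell^2}{\ell}-r.
\]
Now apply \eqref{eq:liouville}, using $h(\alpha-\beta)\le2h+\log2$ and $\sum_{\ell\le r}\log\ell\ll r$.
\end{proof}

\subsection{Large primes}

\begin{lemma}\label{lem:largeprimes}
Let $0<\eta<1$ and $X\ge3$, and suppose that $r^3\le X^{1-\eta}$.
Then
\[
\sum_{X<\ell\le2X}w_\ell\log\ell\ \ll_\eta\ (1+h)X^{1-\eta/10}.
\]
\end{lemma}

\begin{proof}
We may assume that $X$ is large.
The primes which ramify in $\Q(j(E))$ contribute $O(r^2(1+h))$, which is acceptable.
For the other primes, $v_\ell$ is integer-valued on the Galois closure of $\Q(j(E))$, and $rw_\ell$ is at most the number of conjugates of $j(E)$ with supersingular reduction.

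Let $\alpha$ be such a conjugate, and let $E_0/\overline\F_\ell$ be the reduced curve.
Let $\beta$ be the image of $\alpha$ under Frobenius, so that $\beta$ reduces to the $j$-invariant of $E_0^{(\ell)}$.
For the degree form, the lattice $\Hom(E_0,E_0^{(\ell)})$ has rank $4$ and covolume $\ell/4$.
It contains the Frobenius isogeny $\pi$, of length $\sqrt\ell$.
For every $\phi$ in the lattice, $\hat\pi\phi$ is an inseparable endomorphism of a supersingular curve, so its trace is divisible by $\ell$.
Hence the orthogonal projection of the lattice to $\mathbb{R}\pi$ lies in $\frac12\Z\pi$.
It follows that the rank $3$ sublattice orthogonal to $\pi$ has covolume $O(\sqrt\ell)$.

Let $\phi_1,\phi_2$ be the first two vectors of a reduced basis of this sublattice, of degrees $n_1\le n_2$.
Then $n_1n_2^2\ll X$.
Put $\theta=\eta/6$.

Suppose first that $n_1\le X^{1/3-\theta}$.
Then $\hat\phi_1\phi_2$ is a non-scalar endomorphism of degree $n_1n_2\ll X^{2/3-\theta/2}$.
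By Deuring's lifting theorem, $v_\ell(H_\delta(\alpha))\ge1$ for some $\delta\ll X^{2/3-\theta/2}$.
Moreover, $H_\delta(\alpha)\ne0$ because $E$ does not have CM.
By \eqref{eq:liouville}, the sum of $\log\ell$ over all pairs $(\ell,\alpha)$ of this kind is at most
\[
\sum_\alpha\sum_\delta h(H_\delta(\alpha))\ \ll_\varepsilon\ r(1+h)X^{1-\eta/8+\varepsilon}.
\]

Suppose next that $n_1>X^{1/3-\theta}$, so that $n_2\ll X^{1/3+\theta/2}$.
For a suitable sign, $\phi_1\pm\phi_2$ has degree greater than $n_1$.
Both $\phi_1$ and $\phi_1\pm\phi_2$ are primitive and have degree less than $\ell$, so they are cyclic.
Thus $v_\ell(\Phi_n(\alpha,\beta))\ge1$ for two different integers $n\ll X^{1/3+\theta/2}$.
Since $E$ does not have CM, $\Phi_n(\alpha,\beta)\ne0$ for at least one of them.
By \eqref{eq:liouville}, the sum of $\log\ell$ over all pairs $(\ell,\alpha)$ of this kind is
\[
\ll_\varepsilon\ r^2(1+h)X^{2/3+\theta+\varepsilon}\ \le\ r(1+h)X^{1-\eta/6+\varepsilon}.
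\]
We take $\varepsilon=\eta/40$, add the two bounds, and divide by $r$.
\end{proof}

\section{Amplifying the Frobenius congruences}\label{sec:amp}

We now fix the notation for the proof of Theorem \ref{thm:B} and prepare the parts common to both cases.

\subsection{Reduction to an asymptotic statement}
Let $E/\Qbar$ be a non-CM curve, and suppose that $12\mid N$.
Let $D$ be a closed point of $Y$ above $j(E)$.
Its residue field is $K_N$.
Put
\[
d=[K_N:\Q],\qquad\Lambda=\bigl(2\log N-\log\rd(K_N)\bigr)_+.
\]

\begin{proposition}\label{prop:main}
Along any sequence of such pairs $(E,N)$ with $N\to\infty$, $h(E)=o(\log N)$, and $d\le N^4$, we have
$d\ge N^{4-o(1)}e^{-\sqrt2\Lambda}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:B}, assuming Proposition \ref{prop:main}]
Suppose that the theorem fails for some $\varepsilon>0$.
Then there is a sequence of counterexamples with $C\to\infty$.
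Each satisfies $C(1+h(E))<4\log N$, so $N\to\infty$ and $h(E)=o(\log N)$.
Replace $N$ by $12N$.
This multiplies $[K_N:\Q]$ by a bounded factor and does not decrease $\rd(K_N)$.
The new sequence therefore has $d\ll N^{4-\varepsilon}e^{-\sqrt2\Lambda}$, which contradicts the proposition.
\end{proof}

For the rest of the paper we work along a sequence as in Proposition \ref{prop:main}.
Fix $0<\eta<1/200$.
The terms $o(\cdot)$ may depend on $\eta$, and $N$ is taken sufficiently large.
Put
\[
\lambda=\frac{\Lambda}{\sqrt2}+30\eta\log N,\qquad L=e^\lambda.
\]
By \eqref{eq:rd}, we have $\Lambda\le(1+o(1))\log N$, and so $L\le N$.
We will prove that
\begin{equation}\label{eq:goal}
d\ \ge\ N^{4-\eta-o(1)}L^{-2}=N^{4-61\eta-o(1)}e^{-\sqrt2\Lambda}.
\end{equation}
As $\eta$ is arbitrarily small, this proves Proposition \ref{prop:main}.
In the present notation, Proposition \ref{prop:adj} gives
\begin{equation}\label{eq:DD}
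[D,D]\ \ge\ -d\,(\Lambda+o(\log N)).
\end{equation}

\subsection{Isogenies between conjugates}
A Hecke translate of $D$ may have $D$ itself as a component, and this could contribute a negative term to our sums.
We discard the primes for which this happens.
For a CM curve, one would have to discard half of all primes.

Call $\ell$ \textsf{bad} if it divides $N$, or if it divides the degree of a cyclic isogeny of degree at most $N^2$ between two conjugates of $E$.

\begin{lemma}\label{lem:bad}
We have $\sum_{\ell\text{ bad}}\log\ell\ll(\log N)^2$.
\end{lemma}

\begin{proof}
For $\gamma\in\Gal(\Qbar/\Q)$ such that ${}^\gamma E$ is isogenous to $E$, let $n(\gamma)$ be the degree of a cyclic isogeny between them.
Then $n(\gamma^{-1})=n(\gamma)$ and $n(\gamma\gamma')\mid n(\gamma)n(\gamma')$.

Let $G_0$ be the stabilizer of $j(E)$, and let $G_1$ be the group generated by all $\gamma$ with $n(\gamma)\le N^2$.
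Then $G_0\subset G_1$, with index at most $d\le N^4$.
Each strict inclusion of subgroups at least doubles the index, so $G_1$ is generated by $G_0$ and $O(\log N)$ elements $\gamma_i$ with $n(\gamma_i)\le N^2$.
Every bad prime divides $N\prod_in(\gamma_i)$.
\end{proof}

Let $\cP$ be the set of primes in $(N^\eta,L]$ which are not bad.
Let $\cM$ be the set of squarefree integers $m\le L$, including $1$, whose prime factors all lie in $\cP$.
Call an effective divisor \textsf{foreign} if none of its points has $j$-invariant conjugate to $j(E)$.
By Lemma \ref{lem:pairing}(1), a foreign divisor pairs non-negatively with every $\dia aD$.

\begin{lemma}\label{lem:foreign}
Let $Z$ be a sum of diamond translates of $D$, and let $m,m'\in\cM$.
\begin{enumerate}
\item The divisor $T_m^tT_mZ-\sigma(m)Z$ is foreign.
\item If $m\ne m'$, then $T_m^tT_{m'}Z$ is foreign.
\item If $m'=m\ell$, then $T_m^tT_{m'}Z\ge\sigma(m)T_\ell Z$.
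\end{enumerate}
\end{lemma}

\begin{proof}
Expand $T_m^tT_{m'}$, using \eqref{eq:TT} at each prime dividing $\gcd(m,m')$.
This gives (3).
Apart from the term $\sigma(m)$ when $m=m'$, each term is a diamond operator composed with a sum over cyclic isogenies of some degree $n$, where $n>1$ and $n\mid mm'$.
We have $n\le N^2$, and no prime factor of $n$ is bad.
Such an isogeny cannot join two conjugates of $E$.
\end{proof}

\subsection{The weights}\label{ss:weights}
For $u\ge0$, put
\[
A=\sum_{m\in\cM}\frac1{\sigma(m)}\ \ge1,\qquad
B(u)=\sum_{\substack{(m,\ell):\ m\ell\in\cM\\ \ell>e^u}}\frac{\log\ell}{\sigma(m\ell)}.
\]
The sum $A$ will count copies of $[D,D]$, and $B(u)$ will count the contributions of Frobenius at the primes above $e^u$.

\begin{lemma}\label{lem:weights}
For all $u\ge0$, we have
$\displaystyle\Bigl|\frac{B(u)}{A}-\frac{(\lambda-u)_+^2}{2\lambda}\Bigr|\le4\eta\log N$.
\end{lemma}

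\begin{proof}
We may assume that $u\le\lambda$.
Put $\kappa=2\eta\log N$.
For $m\in\cM$ and $0\le s\le t\le\lambda$, Mertens' theorem and Lemma \ref{lem:bad} give
\begin{equation}\label{eq:mertens}
\Bigl|\sum_{\substack{\ell\in\cP,\ \ell\nmid m\\ e^s<\ell\le e^t}}\frac{\log\ell}{\ell+1}-(t-s)\Bigr|\le\eta\log N+O(1)\le\kappa.
\end{equation}
For $0\le t\le\lambda$, define
\[
A(t)=\sum_{m\in\cM,\ m\le e^t}\frac1{\sigma(m)},\qquad
I(t)=\int_0^tA(s)\,ds=\sum_{m\in\cM,\ m\le e^t}\frac{t-\log m}{\sigma(m)}.
\]
Summing first over $\ell$ in $B(u)$ and using \eqref{eq:mertens}, we get
\begin{equation}\label{eq:BI}
|B(u)-I(\lambda-u)|\le\kappa A.
\end{equation}
Since $\log m=\sum_{\ell\mid m}\log\ell$ for squarefree $m$, the same argument shows that
\[
tA(t)-I(t)=\sum_{m\in\cM,\ m\le e^t}\frac{\log m}{\sigma(m)}
\]
differs from $I(t)$ by at most $\kappa A(t)$.
In other words,
\[
(t-\kappa)A(t)\ \le\ 2I(t)\ \le\ (t+\kappa)A(t).
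\]
Thus $I(t)/(t+\kappa)^2$ is non-decreasing on $[0,\lambda]$, and $I(t)/(t-\kappa)^2$ is non-increasing on $(\kappa,\lambda]$.
Comparing with $t=\lambda$ gives
\[
\frac{(t-\kappa)_+^2}{2(\lambda-\kappa)}\ \le\ \frac{I(t)}{A}\ \le\ \frac{(t+\kappa)^2}{2(\lambda+\kappa)}.
\]
Hence $|I(t)/A-t^2/(2\lambda)|\le\kappa$, and the lemma follows from \eqref{eq:BI}.
\end{proof}

The remaining argument depends on the size of the group
\[
S=\{a\in(\Z/N\Z)^\times:\dia aD=D\}.
\]

\section{Points with small diamond stabilizer}\label{sec:small}

Here we prove \eqref{eq:goal} when $\#S\le N^{1-\eta}$.
In this case $T_\ell D$ and $T_\ell^tD$ are almost always different, and we use both.

\subsection{Ratios lying in $S$}

\begin{lemma}\label{lem:rare}
The sum of $1/(ab)$ over all $a,b\in\cM$ with $(a,b)\ne(1,1)$ and $a/b\in S$ is $o(1)$.
\end{lemma}

\begin{proof}
Fix $b$, let $N^\eta\le X\le N$, and let $R$ be the number of positive integers $a\le X$ whose class lies in $bS$.
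Put $k=\lceil1/\eta\rceil$, so that $X^k\ge N$.
A product of $k$ such integers is at most $X^k$ and has class in $b^kS$.
There are at most $2\#S\,X^k/N$ integers with these properties.
By the divisor bound, each is such a product in at most $N^{o(1)}$ ways.
Hence $R\le XN^{-\eta/k+o(1)}$.

In each pair $(a,b)$ under consideration, one entry exceeds $N^\eta$, and by symmetry we may assume that it is $a$.
Summing over dyadic ranges of $a$, and then over $b\le N$, bounds the sum by $N^{-\eta/k+o(1)}$.
\end{proof}

\subsection{The amplified divisor}
Put $c_m=2^{-\nu(m)/2}/\sigma(m)$ and
\[
Z=\sum_{m\in\cM}c_m\prod_{\ell\mid m}(T_\ell+T_\ell^t)\,D=\sum_{m\in\cM}c_m\sum_{n\mid m}\dia n^{-1}T_mD.
\]
By Lemma \ref{lem:pairing},
\[
[Z,Z]=\sum_{m,m'\in\cM}c_mc_{m'}\sum_{n\mid m,\ n'\mid m'}\bigl[D,\ \dia{n/n'}T_m^tT_{m'}D\bigr].
\]
By Lemma \ref{lem:foreign}, the point $D$ occurs in the second argument only when $m=m'$ and $n/n'\in S$, and then with multiplicity $\sigma(m)$.
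All other components contribute non-negatively.

We first count the copies of $[D,D]$.
The terms with $n=n'$ give
\[
\sum_{m\in\cM}c_m^2\,2^{\nu(m)}\sigma(m)=A.
\]
If $n\ne n'$, write $n=n_0a$ and $n'=n_0b$ with $a,b$ coprime, and write $m=abm_0$, so that $n_0\mid m_0$.
For fixed $a,b$, these terms give at most $A/(ab)$.
By Lemma \ref{lem:rare}, the total coefficient of $[D,D]$ is therefore $(1+o(1))A$.

Next consider the terms with $m'=m\ell$ and $n'\in\{n,n\ell\}$.
By Lemma \ref{lem:foreign}, the second argument is foreign, and it is at least $\sigma(m)T_\ell D$ or $\sigma(m)T_\ell^tD$, respectively.
By Proposition \ref{prop:frob}(1), each of these pairings is at least $\sigma(m)\,d\log\ell$.
Together with the terms in which $m$ and $m'$ are exchanged, they contribute at least
\[
2\sum_{m\ell\in\cM}c_mc_{m\ell}\cdot2^{\nu(m)+1}\,\sigma(m)\,d\log\ell\ =\ 2\sqrt2\,d\,B(0).
\]
By \eqref{eq:DD}, Lemma \ref{lem:weights}, and the definition of $\lambda$, we conclude that
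\[
[Z,Z]\ \ge\ dA\bigl(\sqrt2\,\lambda-\Lambda-12\eta\log N-o(\log N)\bigr)\ \ge\ d.
\]

On the other hand, $\nu(m)\le1/\eta$ for $m\in\cM$, so $\deg Z=d\sum_m2^{\nu(m)/2}\ll_\eta dL$.
By \eqref{eq:isog}, the curves in the support of $Z$ have height $O(\log N)$.
Proposition \ref{prop:hodge} gives
\[
d\ \ll_\eta\ \frac{d^2L^2\log N}{\varpi},
\]
and \eqref{eq:goal} follows.

\section{Points with large diamond stabilizer}\label{sec:large}

It remains to prove \eqref{eq:goal} when $\#S>N^{1-\eta}$.
We can now make $D$ invariant under all diamond operators at little cost.
After this, $T_\ell$ and $T_\ell^t$ act in the same way, and the second branch of Frobenius makes up for the loss.

\subsection{The amplified divisor}
Let $D^+$ be the sum of the distinct diamond translates of $D$, and let $d^+$ be its degree.
Then $d^+\le dN^\eta$.
By \eqref{eq:DD} and Lemma \ref{lem:pairing},
\[
[D^+,D^+]\ \ge\ -d^+(\Lambda+o(\log N)).
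\]
Put
\[
Z=\sum_{m\in\cM}\frac{1}{\sigma(m)}\,T_mD^+,
\]
so that $\deg Z\le d^+L$.
Expand $[Z,Z]$ as before.
Lemma \ref{lem:foreign} and both parts of Proposition \ref{prop:frob} give
\begin{equation}\label{eq:ZZ}
[Z,Z]\ \ge\ A\,[D^+,D^+]+2d^+\Sigma,\qquad
\Sigma=\sum_{m\ell\in\cM}\max(1,\,2-4w_\ell)\,\frac{\log\ell}{\sigma(m\ell)}.
\end{equation}

\subsection{The loss at supersingular primes}
Let $r=[\Q(j(E)):\Q]$, and let $W$ be the interval $(r,\,r^3N^\eta]$.
By Lemma \ref{lem:smallprimes} and the Cauchy--Schwarz inequality,
\[
\sum_{\ell\in\cP,\ \ell\le r}w_\ell\frac{\log\ell}{\ell}\ \ll\ \sqrt{(1+h(E))\log N}=o(\log N).
\]
If $r^3N^\eta\le X\le N$, then $r^3\le X^{1-\eta}$.
Applying Lemma \ref{lem:largeprimes} to dyadic ranges, we get
\[
\sum_{\ell\in\cP,\ \ell>r^3N^\eta}w_\ell\frac{\log\ell}{\ell}\ \ll_\eta\ (1+h(E))N^{-\eta^2/10}=o(1).
\]
In $\Sigma$, we use the lower bound $1$ for $\ell\in W$ and the lower bound $2-4w_\ell$ for $\ell\notin W$.
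With $u=\log r$, this gives
\[
\Sigma\ \ge\ 2B(0)-B(u)+B(3u+\eta\log N)-o(A\log N).
\]
For every $u\ge0$ we have
\[
\frac{(\lambda-u)_+^2-(\lambda-3u)_+^2}{2\lambda}\ \le\ \frac\lambda4.
\]
Indeed, the left side equals $2u-4u^2/\lambda$ for $u\le\lambda/3$, and it is at most $2\lambda/9$ otherwise.
The function $(\lambda-u)_+^2/(2\lambda)$ is $1$-Lipschitz for $u\ge0$, so Lemma \ref{lem:weights} yields
\[
\Sigma\ \ge\ A\bigl(\tfrac34\lambda-17\eta\log N-o(\log N)\bigr).
\]

\subsection{End of the proof}
Since $3/2>\sqrt2$, we have $\frac32\lambda\ge\Lambda+45\eta\log N$.
Substituting into \eqref{eq:ZZ}, we find that
\[
[Z,Z]\ \ge\ d^+A\bigl(\tfrac32\lambda-\Lambda-34\eta\log N-o(\log N)\bigr)\ \ge\ d^+.
\]
Proposition \ref{prop:hodge} and \eqref{eq:isog} now give $d^+\ll(d^+)^2L^2\log N/\varpi$.
As $d^+\le dN^\eta$, this proves \eqref{eq:goal}.
The proofs of Proposition \ref{prop:main} and of Theorems \ref{thm:A} and \ref{thm:B} are complete. \qed

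\end{document}
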